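\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Ad}{{\rm Ad}}

\theoremstyle{plain}
\newtheorem{Th}{\indent\sc Theorem}
\newtheorem{Lm}{\indent\sc Lemma}
\newtheorem{Cr}{\indent\sc Corollary}
\newtheorem{Ps}{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{Df}{\indent\sc Definition}
\newtheorem{Rm}{\indent\sc Remark}
\newtheorem{Ex}{\indent\sc Example}

\title{Compact Aspherical Locally Conformally K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two structure theorems for a compact aspherical locally conformally K\"ahler (l.c.K.) manifold of non-K\"ahler type whose fundamental group has property A, as all linear groups do. No symmetry is assumed. The holomorphic structure theorem gives an equivariant meromorphic map from the universal covering to a K\"ahler manifold with a proper Lie group action. Either the fibers are curves which carry the Lee class, or the Lee class is determined by the modular character of that Lie group. The metric structure theorem says that the manifold admits a Vaisman metric if all finitely generated amenable subgroups of its fundamental group are virtually nilpotent. For a linear fundamental group, a Vaisman metric thus exists unless the group contains a solvable subgroup of exponential growth, as it does for Inoue surfaces and Oeljeklaus--Toma manifolds.
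\end{abstract}

\section*{Introduction}

A Hermitian metric on a complex manifold $M$ is {\em locally conformally K\"ahler} (l.c.K.) if its fundamental form satisfies $d\Omega=\theta\wedge\Omega$ with a closed $1$-form $\theta$, the Lee form. It is of {\em non-K\"ahler type} if $\theta$ is not exact, and it is a {\em Vaisman} metric if moreover $\theta$ is parallel. Compact Vaisman manifolds are governed by Sasaki and projective geometry and are well understood \cite{OV}. One therefore wants to know what forces an l.c.K. manifold to admit a Vaisman metric.
\smallskip

Symmetry is one answer. Compact homogeneous l.c.K. manifolds of non-K\"ahler type are Vaisman, by Hasegawa and Kamishima \cite{HK} and by Gauduchon, Moroianu and Ornea \cite{GMO}. Invariant structures of reductive groups are treated in \cite{ACHK}, nilmanifolds with an invariant complex structure in \cite{S}, and various classes of solvmanifolds in \cite{AO}, \cite{Kan}. On the other side, there are Inoue surfaces and Oeljeklaus--Toma manifolds \cite{OT} which are l.c.K. and have no Vaisman metric \cite{Be}, \cite{Kas}. These examples are aspherical and their fundamental groups are solvable of exponential growth. The positive results just quoted assume invariance under a transitive Lie group and reduce the problem to a Lie algebra.
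\smallskip

In this paper the Lie group is replaced by a topological hypothesis. Let $M$ be a compact aspherical l.c.K. manifold of non-K\"ahler type whose fundamental group $\pi$ has Yu's property A. Linear groups, amenable groups, hyperbolic groups and discrete subgroups of connected Lie groups all have this property. We construct on $M$ a canonical singular foliation with a transverse K\"ahler structure, and show that it behaves either like the canonical foliation of a Vaisman manifold or like the foliation of an Inoue surface (Theorem 1). We deduce that {\em $M$ admits a Vaisman metric if every finitely generated amenable subgroup of $\pi$ is virtually nilpotent} (Theorem 2). In particular, {\em if $\pi$ is linear, then $M$ admits a Vaisman metric or $\pi$ contains a solvable subgroup of exponential growth} (Corollary 1). This applies to every l.c.K. manifold of non-K\"ahler type with the homotopy type of a compact aspherical locally homogeneous space of a reductive or nilpotent group, whatever its complex structure (Theorem 3). We do not classify the manifolds without Vaisman metric; see Remark 1.
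\smallskip

The proof has five steps. (1) A coarse index argument shows that $\db$ has no spectral gap on suitably weighted $(n,0)$-forms of the universal covering. This gives equivariant holomorphic $n$-forms with values in Hilbert spaces, for a whole interval of weights. (2) These forms define the foliation, and the closure of its holonomy is a Lie group $G$. (3) The quotient of two forms of different weights gives a primitive $h$ of the Lee class which is pluriharmonic along the leaves. By Stokes' formula, $h$ is constant along the leaves or the leaves are curves. (4) In the first case $G$ is not unimodular, which forces exponential growth in an amenable subgroup of $\pi$. (5) In the second case the leafwise dual of $\partial h$ is a meromorphic vector field. If $\Omega$ is $d_\theta$-exact, step (3), applied on a polar divisor, shows that there are no poles. The flow then generates a compact torus, and a criterion of Istrati gives a Vaisman metric.
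\smallskip

Several ideas come from elsewhere. Twisting by a line bundle whose curvature is the K\"ahler form of a covering is due to Gromov \cite{Gr}, and Poincar\'e series of $L^2$ canonical forms are used throughout Koll\'ar's book \cite{Ko}. The link between coarse index theory and zero in the spectrum is explained in \cite{L}, \cite{Ro}. The group $G$ is modelled on Molino's theory of Riemannian foliations \cite{Mo}. We also rely on the pseudoeffectivity of the Lee class, proved recently by Pan, Sheng and You \cite{PSY} and by Gentili and Otiman \cite{GO}.

\section{Preliminaries}

Throughout, $(M,\Omega,\theta)$ is a compact connected aspherical l.c.K. manifold of non-K\"ahler type and of complex dimension $n\ge2$, and $\pi=\pi_1(M)$ has property A, unless stated otherwise. On the universal covering $X$ write $\theta=-df$. Then $\omega=e^f\Omega$ is K\"ahler, and
$$f\circ\gamma=f+\log\chi(\gamma),\qquad \gamma^*\omega=\chi(\gamma)\,\omega\qquad(\gamma\in\pi)$$
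for a non-trivial character $\chi:\pi\to\R_{>0}$. Lengths and volumes on $X$ refer to $\Omega$ unless another metric is named.

\begin{Df}
A form $a$ on $X$ has {\em weight} $t$ if $\gamma^*a=\chi(\gamma)^ta$ for all $\gamma$. We call $\Omega$ {\em $d_\theta$-exact} if $\Omega=d\psi-\theta\wedge\psi$ on $M$, that is, if $\omega$ is the differential of a form of weight $1$.
\end{Df}

\begin{Df}
Let $W$ be a compact connected complex manifold, $Y\to W$ a connected Galois covering with group $\Gamma$, and $\chi:\Gamma\to\R_{>0}$ a character. A {\em unitary section of weight $t$} of a holomorphic line bundle $E$ on $W$ is a non-zero holomorphic section $\sigma$ of $E\otimes\cH$ over $Y$ such that
$$\gamma^*\sigma=\chi(\gamma)^{t/2}\,U(\gamma)\sigma\qquad(\gamma\in\Gamma),$$
where $U$ is a unitary representation on the Hilbert space $\cH$. It is {\em tempered} if $U$ is weakly contained in the regular representation.
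\end{Df}

Tensor products of unitary sections are unitary sections, and are tempered if one factor is. Sections of the same bundle and weight have a direct sum. The coefficients $\langle\sigma,a\rangle$, $a\in\cH$, generate a coherent ideal which descends to $W$. After a modification $\hat W\to W$ making this ideal principal, we have locally $\sigma=s\sigma'$ with $s$ scalar and $\sigma'$ nowhere zero. So $[\sigma]$ is a holomorphic map from the induced covering $\hat Y$ to $\bP(\cH)$. The pull-back $\ddb\log|\sigma'|^2$ of the Fubini--Study form descends to $\hat W$, where it is the curvature form of a line bundle.

We pass to limits by ultraproducts. Let $\sigma_j$ be smooth sections with the above equivariance and weights $t_j\to t$, locally bounded together with all derivatives, and with $\db\sigma_j\to0$. Their ultralimit is a holomorphic equivariant section of weight $t$, with values in the ultraproduct of the Hilbert spaces. Its norm is the locally uniform ultralimit of the norms. An ultraproduct of tempered representations is tempered.
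\smallskip

We use the following results.
\begin{itemize}
\item[(P1)] There is $v\in L^1(M)$ such that $f+v$ is plurisubharmonic (\cite[Cor.~3.6]{PSY}, \cite[Thm.~1.1]{GO}). By Demailly's regularization theorem \cite[Thm.~3.2]{DP}, $v$ is the decreasing limit of functions $v_j$, smooth except for logarithmic poles along analytic sets, with $\ddb(f+v_j)\ge-\varepsilon_j\Omega$ and $\varepsilon_j\to0$. We normalize $v_j\le0$. By Skoda's theorem we can fix $t_0\in(0,1)$ with $e^{-t_0v}\in L^n(M)$.
\item[(P2)] Property A \cite{NY} gives, for each $\varepsilon>0$, smooth functions $\rho_i$ on $X$ whose supports have uniformly bounded diameter, with $\sum\rho_i^2=1$ and $\sum|d\rho_i|^2\le\varepsilon$. It passes to subspaces, and it implies that the coarse assembly map $KX_*(A)\to K_*(C^*A)$ is an isomorphism for every closed $A\subset X$ \cite{Y}. As $X$ is uniformly contractible, $KX_*(X)$ is the locally finite $K$-homology $K_*(X)$ \cite{HR}.
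\item[(P3)] A dense subgroup of a connected non-solvable Lie group contains, in every neighborhood of the identity, two elements which freely generate a free group \cite{BG}.
\item[(P4)] A compact l.c.K. manifold of non-K\"ahler type admits a Vaisman metric if its group of biholomorphisms contains a compact torus whose Lie algebra $\mathfrak t$ satisfies $\mathfrak t\cap J\mathfrak t\ne0$ \cite{I}.
\end{itemize}

\begin{Lm}\label{morse}
Let $\hat M\to M$ be a modification and $\alpha\ge0$ a smooth curvature form of a line bundle on $\hat M$. Then $\alpha^n=0$, and $\int_P\alpha^{n-1}=0$ for every prime divisor $P\subset\hat M$.
\end{Lm}

\begin{proof}
$M$ is not Moishezon. Otherwise the $\partial\db$-lemma would give a pluriharmonic function $f'$ with $f'\circ\gamma=f'+\log\chi(\gamma)$. Stokes' formula for $e^{-(n-1)f'}\db f'\wedge\omega^{n-1}$ would then make $f'$ constant; this is Vaisman's argument \cite{V1}.

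By Demailly's Morse inequalities \cite{D1}, every curvature form $\kappa$ of a line bundle therefore has $\int\kappa^n\le0$ over the set where $\kappa$ has at most one negative eigenvalue. Hence $\alpha^n=0$. Now let $\kappa=N\alpha+\kappa_P$, with $\kappa_P$ a curvature form of ${\mathcal O}(P)$. The negative eigenvalues of $\kappa$ are bounded independently of $N$. So $\kappa^n=O(N^{n-2})$ where at least two are negative, and the Morse integral is a positive multiple of $N^{n-1}\int_P\alpha^{n-1}+O(N^{n-2})$.
\end{proof}

\section{Unitary sections of the canonical bundle}

In this section we prove that $K_M$ has tempered unitary sections of all small positive weights. Fix $t\in(0,t_0)$ and put
$$\|u\|^2=\int_X|u|^2e^{-tf}\,dV$$
for $(n,q)$-forms $u$. A subscript restricts the domain of integration. Consider the gap condition
\begin{equation}\tag{G}
\|\db u\|\ge c\|u\|\quad\text{for some $c>0$ and all compactly supported $(n,0)$-forms $u$.}
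\end{equation}

\begin{Lm}\label{poincare}
If {\rm (G)} fails, then $K_M$ has a tempered unitary section of weight $t$.
\end{Lm}

\begin{proof}
Zero is in the spectrum of $\db^*\db$. Choose unit vectors $u_j$ in the spectral subspaces for $[0,1/j]$. By elliptic estimates, $u_j$ is bounded and $\db u_j\to0$ in every weighted Sobolev norm. Put
$$\sigma_j=\big(\chi(\gamma)^{-t/2}\gamma^*u_j\big)_{\gamma\in\pi}.$$
This is an $\ell^2(\pi)$-valued form, equivariant of weight $t$ for the regular representation. The integral of $|\sigma_j|^2e^{-tf}$ over a fundamental domain is $1$. So the ultralimit is non-zero, and it is the required section.
\end{proof}

We now assume (G) and look for a contradiction. Since $X$ is contractible, $\omega=d\beta$ for some real $1$-form $\beta$. Let $\cL$ be the trivial Hermitian line bundle with connection $d-i\beta$; it is holomorphic with curvature form $\omega$. {\em In the rest of this section all forms take values in $\cL$.} Let $D=\db+\db^*$ be the Dolbeault operator on $(n,\bullet)$-forms for the norm $\|\cdot\|$. It is essentially self-adjoint. Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

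\begin{Lm}\label{tail}
There are $\delta\in(0,t)$, $T_0$ and $C$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\|u\|_{\{f<-T\}}\le C\|\db u\|+CT^{-1}\|u\|$ for all $T\ge2T_0$ and all $(n,0)$-forms $u$ in the domain of $D$.
\item[\rm(b)] A holomorphic $(n,0)$-form $H$ with $\|\min(1,e^{\delta f/2})H\|<\infty$ has $\|H\|<\infty$.
\end{itemize}
\end{Lm}

\begin{proof}
Take $\rho_i$ as in (P2). Each support lies in $\gamma K$ for some $\gamma\in\pi$ and a fixed compact set $K$. The form $\chi(\gamma)(\gamma^{-1})^*\beta$ is another primitive of $\omega$, so it is the connection form of $\cL$ in another unitary frame. If $\gamma K$ meets $\{f<-T_0\}$, its norm on $\gamma K$ is at most $C_\varepsilon e^{-T_0}$. For $u$ supported in $\{f<-T_0\}$, condition (G) therefore gives
$$c\|\rho_iu\|\le\|\rho_i\db u\|+\big\||d\rho_i|\,u\big\|+C_\varepsilon e^{-T_0}\|\rho_iu\|.$$
Choose $\varepsilon$ small and then $T_0$ large, and sum the squares. We get
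\begin{equation}\label{gap}
\|\db u\|\ge\tfrac c2\|u\|\qquad\text{if }\ {\rm supp}\,u\subset\{f<-T_0\}.
\end{equation}
For (a), apply this to $\zeta(2f/T+2)\,u$. For (b), choose $\delta$ with $\delta\sup|df|\le c/4$ and apply it to
$$H_N=\zeta(f+T_0+2)\min(1,e^{\delta(f+N)/2})H.$$
Since $\|\db H_N\|\le C_H+\frac c4\|H_N\|$, the norms $\|H_N\|$ stay bounded as $N\to\infty$.
\end{proof}

The curvature of $\cL$ is $e^f\Omega$, and all other curvature and torsion terms are bounded. So the Bochner--Kodaira formula gives, for $w$ of bidegree $(n,q)$ with $q\ge1$,
\begin{equation}\label{bk}
\|\nabla w\|+\|e^{f/2}w\|\le C(\|Dw\|+\|w\|).
\end{equation}
For $u$ of bidegree $(n,0)$ and $T\ge0$, the usual elliptic estimate gives
\begin{equation}\label{ell}
\|\nabla u\|_{\{f<2-T\}}\le C\big(\|\db u\|+\|u\|_{\{f<3-T\}}\big).
\end{equation}
Finally, by the inequalities of Kato, Sobolev and H\"older, every function $b\ge0$ on $M$ satisfies
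\begin{equation}\label{sob}
\int_X b\,|w|^2e^{-tf}\,dV\le C\|b\|_{L^n(M)}\big(\|\nabla w\|^2+\|w\|^2\big).
\end{equation}

\begin{Lm}\label{isolated}
On $(n,0)$-forms, the spectrum of $D^2$ does not accumulate at $0$.
\end{Lm}

\begin{proof}
Suppose it does. For each $\varepsilon>0$ there is then a smooth $(n,0)$-form $u$ with $\|u\|=1$, orthogonal to the holomorphic $L^2$ forms, such that $w=\db u$ satisfies $\|w\|+\|Dw\|\le\varepsilon$. We shall find a holomorphic $H$ with $\|u-H\|<1$, which is absurd. We use parameters $T$, $\varepsilon$, $N$, chosen in this order; the constants $C$ do not depend on them.
\smallskip

{\em Step 1. Cutting off.} Let $\ell$ be a regularized maximum of $f+v_j$ and $-N$, with $j$ so large that $\varepsilon_j\le e^{-N-2}/2$. It is smooth, equals $-N$ on $\{f<-N-2\}$, and satisfies
$$f+v\le\ell\le\max(f,-N)+1,\qquad\ddb\ell\ge-\tfrac12\omega.$$
Put $\kappa=\zeta(\ell+T)\zeta(f)$ and $g=\db((1-\kappa)u)=g_1+\db\ell\wedge g_2$, where
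$$g_1=(1-\kappa)w-\zeta(\ell+T)\zeta'(f)\,\db f\wedge u,\qquad g_2=-\zeta'(\ell+T)\zeta(f)\,u.$$
We claim that, given $\eta>0$, we can choose $T$ and $\varepsilon$ so that for all large $N$
\begin{equation}\label{cost}
\|\kappa u\|^2+\int_X\big(e^{-f}|g_1|^2+|g_2|^2\big)e^{-t(f+v)}\,dV\le\eta.
\end{equation}
The form $(1-\kappa)w$ is supported in $\{f\ge-T-1\}$. By (\ref{bk}) and (\ref{sob}) it contributes at most $Ce^T\varepsilon^2$. The other terms are bounded by $C|u|^2e^{-t(f+v)}$ and are supported in
$$\{\ell\le1-T,\ f\le1\}\subset\{f\le-T/2\}\cup\{v\le1-T/2,\ f\le1\}.$$
On the first set use (\ref{sob}), (\ref{ell}) and Lemma \ref{tail}(a). On the second use (\ref{sob}) and (\ref{ell}), with $b$ equal to $e^{-tv}$ times the characteristic function of $\{v\le1-T/2\}$. The total is at most $C\varepsilon^2$ plus a quantity tending to $0$ as $T\to\infty$. This proves the claim.
\smallskip

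{\em Step 2. Solving $\db$.} We adapt H\"ormander's method \cite[Ch.~VIII]{D2} to the incomplete metric $\omega$. Put
$$\tau(x)=(t-\delta)x+\delta\log(e^x+e^{-T}),\qquad\varphi=\tau(\ell).$$
Then $\tau$ is convex, $0<\tau'<1$, $\tau(x)\ge tx$, and $\tau''\ge\delta/6$ on $[-T,1-T]$. The metric $e^{-\varphi}$ on $\cL$ has curvature
$$\Theta\ge\tfrac12\omega+\tau''(\ell)\,i\partial\ell\wedge\db\ell.$$
Choose a convex function $\lambda$ with $\lambda(0)=0$, $0\le\lambda'\le1$, and $\lambda''\ge1/(2N)$ on $[-N,-N/2]$. The K\"ahler metric $\omega_N=\omega+\ddb\lambda(\ell)$ satisfies
$$\omega_N\ge\tfrac12\omega+\lambda''(\ell)\,i\partial\ell\wedge\db\ell.$$
The function $\rho=1-\zeta(4\ell/N+3)$ equals $1$ where $\ell\ge-N/2$ and has $|d\rho|^2_{\omega_N}\le C/N$. It is supported in $\{f\ge-N\}$, where $\omega_N$ dominates a multiple of the complete metric $\Omega$.

Write $\|\cdot\|_N$ for the $L^2$ norms defined by $\omega_N$ and $e^{-\varphi}$, and use the maximal extension of $\db$. Let $a$ be a $\db$-closed $(n,1)$-form in the domain of $\db^*$. The Bochner--Kodaira inequality applies to $\rho a$ and gives
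$$\big\langle[\Theta,\Lambda]\rho a,\rho a\big\rangle_N\le2\|\db^*a\|_N^2+CN^{-1}\|a\|_N^2.$$
For $(n,1)$-forms, $\langle[\Theta,\Lambda]^{-1}g,g\rangle_N$ does not depend on the K\"ahler metric. It is at most $C\eta$, by (\ref{cost}) and the lower bound for $\Theta$. Moreover $(1-\rho)g=(1-\rho)g_1$ is supported in $\{f\ge0,\ v\le-N/2\}$. So $\|(1-\rho)g\|_N\to0$ as $N\to\infty$, by dominated convergence. Hence
$$|\langle g,a\rangle_N|\le C\sqrt\eta\,\|\db^*a\|_N+\eta_N\|a\|_N,\qquad\eta_N\to0.$$
As $g$ is closed, this holds for every $a$ in the domain of $\db^*$. By the Hahn--Banach theorem,
$$g=\db u_N+r_N,\qquad\|u_N\|_N\le C\sqrt\eta,\qquad\|r_N\|_N\le\eta_N.$$
On compact sets $\varphi$ is bounded above and $\lambda(\ell)$ is bounded in $L^1$, so the mass of $\omega_N$ is locally bounded. Since
$$|r_N|^2\,dV\le({\rm tr}_\Omega\,\omega_N)\,|r_N|_{\omega_N}^2\,dV_{\omega_N},$$
the Cauchy--Schwarz inequality shows that $r_N\to0$ in $L^1_{\rm loc}$.
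\smallskip

{\em Step 3. The limit.} On $\{f>-N\}$ we have $Ce^{-\varphi}\ge e^{-tf}\min(1,e^{\delta(f+T)})$. So a subsequence of $(1-\kappa)u-u_N$ converges weakly to a holomorphic form $H$ with
$$\big\|\min(1,e^{\delta(f+T)/2})(u-H)\big\|\le C\sqrt\eta.$$
By Lemma \ref{tail}(b), $\|H\|<\infty$. Lemma \ref{tail}(a) then gives
$$\|u-H\|\le C\sqrt\eta+C\varepsilon+CT^{-1}\|u-H\|.$$
Thus $\|u-H\|<1$ for suitable $\eta$, $T$ and $\varepsilon$.
\end{proof}

\begin{Ps}\label{sections}
For every $t\in(0,t_0)$, the bundle $K_M$ has a tempered unitary section of weight $t$.
\end{Ps}

\begin{proof}
By Lemma \ref{poincare} it is enough to refute (G), so we keep assuming it. We use coarse index theory as in \cite{Ro}. The coarse index ${\rm Ind}\,D\in K_0(C^*X)$ is the class of the graded homomorphism $\vartheta\mapsto\vartheta(D)$ from $C_0(\R)$ to the Roe algebra. Let $J_\pm\subset C^*X$ be the ideals of operators supported near $X_\pm=\{\pm f\ge0\}$. Since $\chi\ne1$, each set $\{\pm f\ge-T\}$ lies in a bounded neighborhood of $X_\pm$. Let $\Pi_q$ be the projection onto bidegree $(n,q)$.

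By Lemma \ref{isolated}, the projection $B$ onto the holomorphic $L^2$ forms of bidegree $(n,0)$ equals $\Pi_0\vartheta(D)$ for some even $\vartheta\in C_c(\R)$. So $B\in C^*X$, and $B\in J_+$ by Lemma \ref{tail}(a).

For any $\vartheta\in C_c(\R)$ and $q\ge1$, the operator $e^{f/2}\Pi_q\vartheta(D)$ is bounded by (\ref{bk}). Hence $\Pi_q\vartheta(D)\in J_-$. Choose an odd $\vartheta_1\in C_c(\R)$ equal to $1/x$ on the support of $\vartheta$, outside a small neighborhood of $0$. By Lemma \ref{isolated},
$$(\Pi_0-B)\vartheta(D)=\Pi_0\,\vartheta_1(D)\,\Pi_1\,D\vartheta(D)\in J_-.$$
Thus $\vartheta(D)\equiv\vartheta(0)B$ modulo $J_-$, and ${\rm Ind}\,D-[B]$ comes from $K_0(J_-)$. It follows that ${\rm Ind}\,D$ is the sum of classes coming from $K_0(J_\pm)=K_0(C^*X_\pm)$.

By (P2), the class $[D]\in K_0(X)$ is then a sum $a_++a_-$ with $a_\pm$ coming from $KX_0(X_\pm)$. By uniform contractibility, $a_\pm$ comes from the $K$-homology of a bounded neighborhood of $X_\pm$, which is not dense in $X$. Restriction to an open coordinate ball gives a homomorphism $K_0(X)\to\Z$. It is independent of the ball, because $X$ is connected. So it vanishes on $a_+$ and $a_-$. But it sends $[D]$ to a generator, a contradiction.
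\end{proof}

\section{A holomorphic structure theorem of compact aspherical l.c.K. manifolds}

We shall need the following construction on divisors of $M$ as well as on $M$, so we work with general data:
\begin{itemize}
\item $W$, $Y$, $\Gamma$, $\chi$ as in Definition 2;
\item a closed $(1,1)$-form $\omega\ge0$ of weight $1$ on $Y$, positive on a dense open set;
\item a class $\cS$ of unitary sections, closed under tensor products and direct sums. For a fixed line bundle $E$ and an open interval $I$, it contains a section of $E$ of each weight in $I$.
\end{itemize}

Choose $\sigma\in\cS$ such that the generic rank $r$ of $\Phi=[\sigma]$ is maximal, and put $m=\dim W-r$. Pass to a modification $\hat W$ on whose covering $\hat Y$ the map $\Phi$ is holomorphic, and let $\alpha$ be the pull-back of the Fubini--Study form. Let $Y^0\subset\hat Y$ be the complement of a $\Gamma$-invariant proper analytic subset, such that $\Phi$ has rank $r$ on $Y^0$. We may shrink $Y^0$ when needed, and we identify it with an open subset of $Y$.

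The {\em leaves} are the connected components of the fibers of $\Phi$ in $Y^0$. For every $\sigma'\in\cS$, the map $[\sigma']$ is constant on the leaves, since otherwise $[\sigma\otimes\sigma']$ would have larger rank.

\begin{Lm}\label{base}
Let $u:Y^0\to\R^k$ be real analytic and constant on the leaves, with $u\circ\gamma-u$ constant for each $\gamma\in\Gamma$. Then there are
\begin{itemize}
\item a connected K\"ahler manifold $Z$ of dimension $r$, a closed group $G$ of holomorphic isometries of $Z$, and a homomorphism $\varrho:\Gamma\to G$ with dense image;
\item a $\Gamma$-invariant open set $Y^1$ with $Y^0\subset Y^1\subset\hat Y$, and an equivariant holomorphic surjection $p:Y^1\to Z$,
\end{itemize}
such that $\Phi$ is $p$ followed by an isometric immersion, $u$ descends to $Z$, and $Y^1/\Gamma\to Z/G$ is proper.
\end{Lm}

\begin{proof}
A point of $Y^0$ determines a germ of an $r$-dimensional submanifold of $\bP(\cH)$, namely the local image of $\Phi$, and a germ of a real analytic map on it, induced by $u$. Let $Z$ be the set of these pairs of germs, with the sheaf topology. It is Hausdorff by the identity theorem. So it is a connected complex manifold immersed in $\bP(\cH)$, and $p:Y^0\to Z$ is a surjective submersion. The group $\Gamma$ acts isometrically on $Z$; let $G$ be the closure of its image. The isometry group of a connected Riemannian manifold, complete or not, is a Lie group acting properly. Let $Y^1$ be the largest open set to which $p$ extends holomorphically.

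Let $Q\subset Z$ be compact. We must show that $p^{-1}(GQ)$ is closed in $\hat Y$. Choose $\varepsilon$ so that the closed $\varepsilon$-balls about points of $Q$ are compact and lie in coordinate charts. The same then holds for $GQ$. Let $y$ be in the closure of $p^{-1}(GQ)$, and let $U$ be a small coordinate ball about $y$. Any two points of $U\cap Y^0$ can be joined inside $U\cap Y^0$ by a generic broken line of $\alpha$-length less than $\varepsilon/2$. So $p(U\cap Y^0)$ lies in one of the above balls, and $U\subset Y^1$ by Riemann's extension theorem. Finally $p(y)\in GQ$, since $GQ$ is closed.
\end{proof}

Let $\sigma_t,\sigma_{t'}\in\cS$ be sections of $E$ of weights $t<t'$ in $I$, and put
\begin{equation}\label{defh}
h=\frac1{t'-t}\log\frac{|\sigma_{t'}|^2}{|\sigma_t|^2},\qquad\text{so that}\quad h\circ\gamma=h+\log\chi(\gamma).
\end{equation}

\begin{Lm}\label{smooth}
We can choose $\hat W$, $Y^0$ and $u$ so that $h$ is smooth on $Y^1$ and $\partial\db h\wedge\alpha^r=0$ there. This remains true when further components are added to $u$. In particular, finitely many functions $h$ can be treated at once.
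\end{Lm}

\begin{proof}
Choose $\hat W$ so that the base ideals of $\sigma_t$ and $\sigma_{t'}$ are principal, with divisors $D_t$ and $D_{t'}$. Let $N\ge2$ be an integer exceeding the absolute values of the coefficients of $D_{t'}-D_t$. Take a section $\sigma''\in\cS$ of $E$ of weight $t+(t'-t)/N$. The sections $\sigma''^{\,\otimes N}$ and $\sigma_t^{\otimes(N-1)}\otimes\sigma_{t'}$ have the same weight, so their direct sum belongs to $\cS$. Therefore the $\Gamma$-invariant function
$$q=\frac{|\sigma''|^{2N}}{|\sigma_t|^{2N-2}\,|\sigma_{t'}|^2}$$
is constant on the leaves. Remove from $Y^0$ the zeros of the three sections, and make $\log q$ a component of $u$. Then $\log q$ is locally bounded on $Y^1$.

At a generic point of a component $\{s=0\}$ of $D_{t'}-D_t$, the function $q$ is comparable to $|s|^{2d}$. The integer $d$ is not divisible by $N$, so $d\neq0$. Hence $Y^1$ misses $D_{t'}-D_t$. It follows that $h$ is smooth on $Y^1$, and that $(t'-t)\ddb h$ is the difference of the Fubini--Study forms pulled back by $[\sigma_{t'}]$ and $[\sigma_t]$. Both maps are constant on the leaves, which gives the equation.
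\end{proof}

\begin{Lm}\label{stokes}
Let $w$ be a smooth real function on $Y^1$ with $\partial\db w\wedge\alpha^r=0$. Then $w$ is constant on the leaves in each of the following cases:
\begin{itemize}
\item[\rm(a)] $m\ge2$ and $w\circ\gamma=w+\log\chi(\gamma)$ for all $\gamma$;
\item[\rm(b)] $m=1$ and $w$ is $\Gamma$-invariant.
\end{itemize}
\end{Lm}

\begin{proof}
Let $\zeta\ge0$ be the pull-back of a smooth $G$-invariant function on $Z$ whose support is compact modulo $G$. Its support is compact modulo $\Gamma$, and $d\zeta\wedge\alpha^r=0$. Apply Stokes' formula on $Y^1/\Gamma$ to
$$\zeta\,e^{-(m-1)w}\,\db w\wedge\omega^{m-1}\wedge\alpha^r\quad\text{in case (a)},\qquad\zeta\,w\,\db w\wedge\alpha^r\quad\text{in case (b)}.$$
In both cases the non-negative form $\zeta\,i\partial w\wedge\db w\wedge\omega^{m-1}\wedge\alpha^r$ must vanish.
\end{proof}

\begin{Ps}\label{dich}
Suppose $m\ge1$. Then one of the following holds.
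\begin{itemize}
\item[\rm(I)] $h$ is not constant on the leaves. In this case $m=1$, and $\chi$ does not factor through a continuous character of $G$.
\item[\rm(II)] $h$ is constant on the leaves. In this case, after adding $h$ to the components of $u$, we have $|\det\Ad\,\varrho(\gamma)|=\chi(\gamma)^{-m}$ for all $\gamma$. Moreover, $\omega$ is not the differential of a form of weight $1$.
\end{itemize}
\end{Ps}

\begin{proof}
If $h$ is not constant on the leaves, then $m=1$ by Lemma \ref{stokes}(a). Suppose that $\chi$ comes from a continuous character of $G$. Averaging over the proper action gives a smooth function $\bar f$ on $Z$ with $\bar f\circ g=\bar f+\log\chi(g)$. Then $h-\bar f\circ p$ is constant on the leaves by Lemma \ref{stokes}(b), a contradiction.

In the other case $h$ descends to $Z$, so $\chi$ extends continuously to $G$. Let $dg$ be a right Haar measure. For a compactly supported form $\nu$ on $Z$ put
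$$\tilde\nu=\int_G\chi(g)^m\,g^*\nu\,dg.$$
This form has weight $-m$, and its support is compact modulo $G$. For $\nu$ of degree $2r$ we can therefore define
$$A(\nu)=\int_{Y^1/\Gamma}p^*\tilde\nu\wedge\omega^m.$$
By Stokes' formula $A$ vanishes on differentials of compactly supported forms, and it is positive on non-zero forms $\nu\ge0$. Hence $A(\nu)=c\int_Z\nu$ with $c>0$, and $A$ is $G$-invariant. On the other hand, the change of variables $g\mapsto g_0g$ gives
$$\widetilde{g_0^*\nu}=\chi(g_0)^{-m}\,|\det\Ad\,g_0|^{-1}\,\tilde\nu.$$
This proves the formula. If $\omega$ had a primitive of weight $1$, then $A$ would vanish, because $\tilde\nu$ is closed.
\end{proof}

We now take $W=M$, $Y=X$, and let $\cS$ consist of all unitary sections of all line bundles on $M$. By Proposition \ref{sections} we may take $E=K_M$ and $I=(0,t_0)$. The foliation by the leaves depends only on the complex manifold $M$. We write $X^0$, $X^1$ for $Y^0$, $Y^1$.

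\begin{Th}
Let $M$ be a compact aspherical l.c.K. manifold of non-K\"ahler type and of dimension $n\ge2$, whose fundamental group $\pi$ has property A. Then there are an integer $m$ with $1\le m\le n-1$, a K\"ahler manifold $Z$ of dimension $n-m$, a Lie group $G$ acting properly on $Z$ by holomorphic isometries, and a homomorphism $\varrho:\pi\to G$ with dense image, with the following properties.

On the universal covering of a modification of $M$ there is an invariant open set $X^1$, whose complement lies in a proper analytic subset, and an equivariant holomorphic surjection $p:X^1\to Z$ such that $X^1/\pi\to Z/G$ is proper. The identity component $G_0$ is solvable, and the normal subgroup $R=\varrho^{-1}(G_0)$ of $\pi$ is amenable. Exactly one of the following holds.
\begin{itemize}
\item[\rm(I)] $m=1$, the character $\chi$ does not factor continuously through $G$, and $\chi$ is non-trivial on $R$.
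\item[\rm(II)] $\chi^{-m}=|\det\Ad\circ\varrho|$, so that $G$ is not unimodular, and $\Omega$ is not $d_\theta$-exact.
\end{itemize}
\end{Th}

\begin{proof}
By Lemma \ref{morse} we have $m\ge1$. If $m=n$, then $h$ is constant by Lemma \ref{stokes}(a), which is impossible. Lemma \ref{base} and Proposition \ref{dich} give $Z$, $G$, $p$ and the alternative. In case (I), $\chi$ is non-trivial on $R$, since otherwise it would factor through the discrete group $\pi/R=G/G_0$.

It remains to study $R$. After tensoring with a tempered section, we may assume that $\sigma$ is tempered, with representation $U$. Let $a$ be a unit vector with $[a]\in\Phi(X^0)$. The function $\phi(\gamma)=|\langle U(\gamma)a,a\rangle|^2$ is a matrix coefficient of the tempered representation $U\otimes\bar U$. It tends to $1$ as $\varrho(\gamma)$ tends to the identity. In particular $\ker\varrho$ fixes $a\otimes\bar a$, so it is amenable by Hulanicki's criterion.

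Suppose that $G_0$ is not solvable. Since $\varrho(R)$ is dense in $G_0$, (P3) gives free generators $\gamma_1,\gamma_2$ of a free subgroup with $\phi(\gamma_1)$ and $\phi(\gamma_2)$ close to $1$. But Kesten's value for the norm of the random walk on a free group gives $\phi(\gamma_1)+\phi(\gamma_2)\le\sqrt3$. So $G_0$ is solvable, and $R$ is amenable.
\end{proof}

\section{A metric structure theorem of compact aspherical l.c.K. manifolds}

In the next two lemmas we assume that $\Omega$ is $d_\theta$-exact, so that we are in case (I). Let $\cF\subset T_X$ be the saturated rank one subsheaf which annihilates the quotients of coefficients of $\sigma$. Choose non-zero coefficients of $\sigma_{t'}$ and $\sigma_t$, and let $F$ be their quotient, a meromorphic function on $X$. Then $(t'-t)h-\log|F|^2$ is constant on the leaves. So $\partial h$ restricts to a non-zero meromorphic $1$-form on $\cF$, and there is a unique meromorphic section $\xi$ of $\cF$ with
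$$\partial h(\xi)=1.$$
It is $\pi$-invariant. By Lemmas \ref{smooth} and \ref{stokes}(b), two functions of the form (\ref{defh}) differ by a function constant on the leaves. Hence $\xi$ does not depend on the choice of $\sigma_t$ and $\sigma_{t'}$.

\begin{Lm}\label{nopole}
The vector field $\xi$ is holomorphic on $M$.
\end{Lm}

\begin{proof}
Suppose that $\xi$ has a pole along a prime divisor $P\subset M$. Near a generic point of $P$, let $\eta$ be a non-vanishing generator of $\cF$. If $\eta$ were transverse to $P$, then $\Phi$ would have rank $n-1$ on $P$, contradicting Lemma \ref{morse}. So $\eta$ is tangent to $P$.

Let $s$ be the canonical section of ${\mathcal O}(P)$, and fix a Hermitian metric on this bundle. For integers $k\ge0$ and $j\ge1$, let $I_{k,j}$ be the set of $t\in(0,t_0)$ for which $K_M$ has a unitary section $\sigma_t$ of weight $t$, divisible by $s^k$, with
$$\sup_M|\sigma_t|^2e^{-tf}\le1,\qquad\sup_P|\sigma_t/s^k|^2e^{-tf}\ge1/j.$$
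These sets are closed in $(0,t_0)$, as one sees by taking ultralimits. They cover $(0,t_0)$ by Proposition \ref{sections}. By Baire's theorem, one of them contains an open interval $I$. For $t\in I$ choose such a section $\sigma_t$; it vanishes to order exactly $k$ along $P$. Define $h$ by two of these sections. Then $h$ is smooth at the generic points of $P$, and $\xi=\eta/\partial h(\eta)$. Since $\xi$ has a pole,
\begin{equation}\label{flat}
\partial h(\eta)=0\quad\text{on }P.
\end{equation}

We apply Section 3 to a resolution $W$ of $P$ and a connected component $Y$ of the induced covering. Take the pull-back of $\omega$, the bundle $E=K_M(-kP)|_W$, and the class generated by the restrictions of $\sigma_t/s^k$, $t\in I$. Each member of this class is the restriction of a unitary section on $X$, so its projectivization is constant along $\eta$. Hence $\eta$ is tangent to the leaves in $Y$, and these have positive dimension.

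Now use Proposition \ref{dich} on $Y$. In case (I) the leaves would be the integral curves of $\eta$ and $h$ would be non-constant on them, contradicting (\ref{flat}). Case (II) is excluded because $\omega$ has a primitive of weight $1$. So $\xi$ has no polar divisor.
\end{proof}

\begin{Lm}\label{torus}
The complex flow $\phi_z$, $z\in\C$, of $\xi$ is contained in a compact torus of biholomorphisms of $M$.
\end{Lm}

\begin{proof}
On $X$ we have $\Phi\circ\phi_z=\Phi$ and $h\circ\phi_z=h+2\,{\rm Re}\,z$ wherever both sides are defined. Let $M^0\subset M$ be the largest open set over which $\Phi$ extends holomorphically with rank $n-1$ and $h$ extends smoothly. It is invariant under the flow. Its complement lies in a proper analytic subset, so it is connected. On $M^0$ the form
$$\alpha+i\partial h\wedge\db h$$
is positive definite, since $\partial h(\xi)=1$, and the flow acts by isometries of this metric.

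The flow also preserves $\Phi$ and $u$, hence $p$. Take $\zeta\ne0$ as in the proof of Lemma \ref{stokes}. Then $\zeta\,i\partial h\wedge\db h\wedge\alpha^{n-1}$ is a non-zero finite invariant measure on $M^0$. A compact set carrying more than half of the mass meets all its translates. Since the isometry group of $M^0$ acts properly, the closure $T$ of the flow in this group is compact. Thus $T$ is a torus.

We claim that if $\phi_{z_j}\to{\rm id}$ locally uniformly on $M^0$, then $\phi_{z_j}\to{\rm id}$ on $M$. Let $x\in M$, and fix concentric coordinate balls $B_1\Subset B_2\Subset B_3\subset X$ about a lift of $x$. There are arbitrarily small polydiscs $\Delta\times\Delta'\subset B_1$ about this lift, with $\Delta$ one-dimensional, such that $\partial\Delta\times\overline{\Delta'}$ lies over $M^0$. Lift $\phi_{z_j}$ so that the lifts converge to the identity near $\partial\Delta\times\overline{\Delta'}$.

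As $\omega$ is exact on $X$, the $\omega$-area of the disc $\phi_{z_j}(\Delta\times\{y\})$ is a boundary integral. So it converges to the area of $\Delta\times\{y\}$, uniformly in $y$. By Lelong's inequality, a holomorphic disc with boundary in $B_1$ which meets $\partial B_2$ has area at least some $c>0$. If the polydisc is small, our discs therefore stay in $B_2$ for large $j$. The maximum principle now proves the claim.

So the homomorphism from the dense subgroup $\{\phi_z\}\subset T$ to the Lie group ${\rm Aut}(M)$ is continuous. It extends to $T$, and its image is the required torus.
\end{proof}

\begin{Ps}\label{exact}
If $\Omega$ is $d_\theta$-exact, then $M$ admits a Vaisman metric.
\end{Ps}

\begin{proof}
The Lie algebra of the torus in Lemma \ref{torus} contains ${\rm Re}\,\xi$ and $J\,{\rm Re}\,\xi$. Apply (P4).
\end{proof}

\begin{Lm}\label{growth}
In case {\rm(II)} of Theorem 1, for every $\gamma$ with $\chi(\gamma)\ne1$ there is $x\in R$ such that the group $\langle x,\gamma\rangle$ is amenable and has exponential growth.
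\end{Lm}

\begin{proof}
The group $\langle R,\gamma\rangle$ is amenable. Let $G_0\supset G_1\supset\cdots$ be the closed derived series of $G_0$, and let $R^{(j)}$ be the derived series of $R$. The groups $G_j$ are connected, and $\varrho(R^{(j)})$ is dense in $G_j$. Since $|\det\Ad\,\varrho(\gamma)|\ne1$, the element $\gamma$ acts with determinant of modulus $\ne1$ on one of the abelian groups $G_j/G_{j+1}$. On the maximal torus of that group its determinant is $\pm1$. So it has an eigenvalue $\lambda$ with $|\lambda|\ne1$ on the quotient vector group.

We obtain a non-zero homomorphism $l:R^{(j)}\to\C$ with $l(\gamma x\gamma^{-1})=\lambda\,l(x)$. Replacing $\gamma$ by a power, we may assume $|\lambda|\ge3$. If $l(x)\ne0$, then $l$ takes $2^{k+1}$ distinct values on the words
$$x^{e_0}\gamma x^{e_1}\gamma\cdots\gamma x^{e_k}\gamma^{-k},\qquad e_i\in\{0,1\},$$
which have length at most $3k+1$.
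\end{proof}

\begin{Th}
Let $M$ be a compact aspherical l.c.K. manifold of non-K\"ahler type and of dimension $n\ge2$, whose fundamental group $\pi$ has property A. Suppose that every finitely generated amenable subgroup of $\pi$ is virtually nilpotent. Then $\Omega$ is $d_\theta$-exact, and $M$ admits a Vaisman metric.
\end{Th}

\begin{proof}
By Lemma \ref{growth} we are in case (I) of Theorem 1. So $\chi$ is non-trivial on $R$, and $R$ is an increasing union of finitely generated virtually nilpotent groups $R_i$ on which $\chi$ is non-trivial.

A finitely generated torsion-free nilpotent group has no homology with coefficients in a non-trivial real character. Indeed, if the character is non-trivial on the center, a central element acts on the homology both trivially and by a scalar $\ne1$. Otherwise one divides by an infinite cyclic central subgroup with torsion-free quotient, and uses induction and the Hochschild--Serre spectral sequence.

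As $\chi$ takes positive values, it stays non-trivial on subgroups of finite index in $R_i$. So $H_*(R_i;\R_{\chi^{\pm1}})=0$ by transfer. Homology commutes with increasing unions, so the same holds for $R$, and then for $\pi$ by the spectral sequence. Since $M$ is aspherical, duality shows that the complex of forms of weight $1$ on $X$ is acyclic. Thus $\Omega$ is $d_\theta$-exact, and Proposition \ref{exact} applies.
\end{proof}

\begin{Cr}
Let $M$ be a compact aspherical l.c.K. manifold of non-K\"ahler type and of dimension $n\ge2$, with $\pi_1(M)\subset GL(N,\C)$. Then $M$ admits a Vaisman metric, or $\pi_1(M)$ contains a finitely generated solvable subgroup of exponential growth.
\end{Cr}

\begin{proof}
Linear groups have property A \cite{GHW}. A finitely generated amenable linear group is virtually solvable, by the Tits alternative. By the theorem of Milnor and Wolf, it is then virtually nilpotent or of exponential growth.
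\end{proof}

\section{L.c.K. structures on locally homogeneous spaces}

Let $L=N\times S$, where $N$ is a simply connected nilpotent Lie group and $S$ is a connected semi-simple Lie group without compact factors. Either factor may be trivial, and the center of $S$ may be infinite. Let $K$ be a maximal compact subgroup of $L$, and let $\Gamma\subset L$ be a torsion-free cocompact lattice. Then $\Gamma\backslash L/K$ is a compact aspherical manifold. The case of abelian $N$ is that of reductive groups, for which invariant l.c.K. structures are studied in \cite{HK} and \cite{ACHK}. In the next theorem neither the metric nor the complex structure is assumed to be invariant.

\begin{Th}
A compact l.c.K. manifold $M$ of non-K\"ahler type and of dimension $n\ge2$ which is homotopy equivalent to $\Gamma\backslash L/K$ admits a Vaisman metric. In particular, $\Gamma$ has odd first Betti number.
\end{Th}

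\begin{proof}
The group $\Gamma$ has property A by \cite{GHW}. Its image in the adjoint group of $S$ is a cocompact lattice \cite[Ch.~V and VIII]{Ra}. An amenable subgroup of this lattice is virtually solvable, hence virtually abelian by the solvable subgroup theorem for non-positive curvature \cite[Ch.~II.7]{BH}. So an amenable subgroup of $\Gamma$ has a subgroup of finite index contained in $N\times A$, where $A\subset S$ is a central extension of an abelian group. As $N\times A$ is nilpotent, Theorem 2 applies. Compact Vaisman manifolds have odd first Betti number \cite{V2}.
\end{proof}

When $S$ is trivial, this combines with Bazzoni's theorem on Vaisman nilmanifolds \cite{Ba}. A nilmanifold of real dimension at least $4$ with an l.c.K. structure of non-K\"ahler type is a quotient of the product of $\R$ and a Heisenberg group. For invariant complex structures this is due to Sawai \cite{S}.

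\begin{Ex}
The hypothesis on amenable subgroups cannot be dropped from Theorem 2. Let $M=({\bf H}^s\times\C)/({\mathcal O}\rtimes V)$ be an Oeljeklaus--Toma manifold. Here ${\mathcal O}$ is the ring of integers of a number field with real places $\iota_1,\dots,\iota_s$ and one complex place $\iota$, and $V$ is a group of totally positive units of rank $s$. The K\"ahler form is $\ddb\big(|z|^2+(y_1\cdots y_s)^{-1}\big)$, where $y_j$ are the imaginary parts of the coordinates on ${\bf H}^s$. So $\chi(e)=|\iota(e)|^2$ for $e\in V$.

The Bergman kernel of ${\bf H}^s$ gives a unitary section of rank $s=n-1$, so the leaves are the copies of $\C$. The closure of $\pi$ acting on ${\bf H}^s$ is $\R^s\rtimes V$. The formula in case (II) reads
$$\iota_1(e)\cdots\iota_s(e)=|\iota(e)|^{-2},$$
which says that $e$ has norm $1$. These manifolds have no Vaisman metric \cite{Be}, \cite{Kas}.
\end{Ex}

\begin{Ex}
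Asphericity cannot be dropped either. The blow-up of a Hopf surface at a point is l.c.K. and has fundamental group $\Z$, but its Euler characteristic is $1$, so it has no Vaisman metric. Nor need the given metric be Vaisman in Theorem 2: there are non-Vaisman left-invariant l.c.K. metrics on $\R\times SL(2,\R)$, and they descend to compact quotients \cite{HK}, \cite{ACHK}.
\end{Ex}

\begin{Rm}
One may expect that a compact aspherical l.c.K. manifold of non-K\"ahler type either admits a Vaisman metric or is finitely covered by a solvmanifold. We have not proved this. For groups with property A, two points remain after Theorem 1: to show that $\Omega$ is always $d_\theta$-exact in case (I), and to classify the manifolds in case (II). Property A was used only in the proof of Proposition \ref{sections}.
\end{Rm}

\end{document}
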